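\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Collapse in head-on soliton collisions in the quasi one dimensional potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study head-on collisions of two identical solitons of the two-dimensional cubic Schr\"odinger equation with harmonic confinement of frequency $\omega$ in one direction. We prove that such a collision can end in collapse, although each soliton is stable and the energy is positive. Let the norm of each soliton be below the critical one by a small fraction $\epsilon$. Then collapse occurs, for an open set of relative phases, at every velocity between $C\sqrt\omega\,\epsilon^{1/4}$ and $c\sqrt\omega\,\epsilon^{-1/4}$, while solitons faster than $C\sqrt\omega\,\epsilon^{-1/4}$ pass through each other. This fixes the order of the critical velocity, so far known from variational estimates. The collapse is caused by a transfer of atoms and takes place before the soliton cores meet.
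\end{abstract}

\maketitle

\section{Introduction}

A soliton that is stable on its own need not survive a meeting with another one. In the one-dimensional cubic equation it always does \cite{ZS}, and the relative phase controls the force between the partners \cite{Gordon}. In a waveguide the wavefunction can also contract transversally, and it may collapse. Parker {\it et al} \cite{Parker} found collapse and a phase dependent transfer of atoms in simulated collisions (see also \cite{Billam}), and Nguyen {\it et al} \cite{Hulet} observed collapse in an experiment. For the two-dimensional system with a quasi 1D harmonic potential, Hung, Matuszewski and Trippenbach \cite{HMT} compared variational estimates of the overlap time and of the collapse time. They predicted collapse below the velocity
\begin{equation}\label{var}
v_c\propto\frac{\sqrt\omega}{\eta}\left[\frac{(\eta-1)^2}{4-\eta^2}\right]^{1/4},\qquad 1<\eta<2,
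\end{equation}
in agreement with their simulations. Here $\eta$ is the total norm in units of the critical one.

The rigorous results on soliton interactions concern other situations. Holmer and Lin \cite{HL} justified the force between distant 1D solitons, and Moutinho \cite{Mou} described slow out-of-phase collisions in 1D. Fast solitons are treated in Refs.~\cite{AFS,LLT}. Collapsing solutions with several peaks were constructed by Merle \cite{Merle}, Fan \cite{Fan}, Martel and Rapha\"el \cite{MaRa}, and, for the Hartree equation, by Schmid and Wu \cite{SW}. In these solutions every peak already carries the critical norm. Negative energy is known to force collapse \cite{Glassey,Liu}, and this criterion has been applied to nearby beams \cite{Berge}. Two distant solitons, however, have positive energy. To our knowledge it has not been proved for any nonlinear Schr\"odinger equation that two stable solitons sent from afar can collapse.

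In this paper we give such a proof for the model of Ref.~\cite{HMT}, with $\eta$ close to $2$. Our main result is that at every velocity in the range
\begin{equation}\label{range}
C\sqrt\omega\,(2-\eta)^{1/4}\le v\le c\sqrt\omega\,(2-\eta)^{-1/4}
\end{equation}
the collision ends in collapse for an open set of small relative phases. Above $C\sqrt\omega\,(2-\eta)^{-1/4}$ the solitons pass through each other for all phases. The precise statement is in Sec.~\ref{crit}. The exponent in Eq.~(\ref{var}) is thus correct, but the mechanism we find involves no overlap of the cores. The relative phase obeys a pendulum equation of fourth order, and its instability moves atoms from one soliton to the other until one of them is supercritical. No step of the argument relies on numerical simulation.

\section{Quasi-1D model}\label{model}

The system is described by
\begin{equation}
i\Psi_t=-\tfrac12(\Psi_{xx}+\Psi_{yy})+\tfrac12\omega^2x^2\Psi-\lambda_{2D}|\Psi|^2\Psi .
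\end{equation}
Let $\ell$ be the soliton width. The substitution $\Psi=(2\lambda_{2D}\ell^2)^{-1/2}u(x/\ell,y/\ell,t/2\ell^2)$ gives
\begin{equation}\label{nls}
iu_t=Hu-f(u),\qquad H=-\Delta+\Omega^2x^2,\qquad f(u)=|u|^2u,\qquad \Omega=\omega\ell^2 .
\end{equation}
We write $r=(x,y)$, $e_y=(0,1)$, $\langle F,G\rangle={\rm Re}\int F\bar G$, and $\|\cdot\|_p$ for the $L^p$ norm. We work in the space $\Sigma$ of functions even in $x$ for which $\|u\|^2=\langle(H+1)u,u\rangle$ is finite. The norm $M(u)=\|u\|_2^2$ and the energy
\[
E(u)=E_0(u)+\Omega^2\|xu\|_2^2,\qquad E_0(u)=\int e(u),\qquad e(u)=|\nabla u|^2-\tfrac12|u|^4,
\]
are conserved. The letters $C$ and $c$ denote large and small positive constants. We use three known facts.

1) Equation (\ref{nls}) is locally well posed in $\Sigma$, with smooth dependence on the data. The Strichartz estimates hold on short time intervals, uniformly in $\Omega\le1$. If the maximal time $T^*$ is finite, then $\|\nabla u\|_2\to\infty$ and $\int^{T^*}\|u\|_4^4\,dt=\infty$ \cite{Caz}. This is what we call collapse.

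2) The Townes soliton is the positive radial solution of $\Delta Q-Q+Q^3=0$. At infinity $Q\sim-Q'\sim c|r|^{-1/2}e^{-|r|}$. Put $M_c=M(Q)=\|\nabla Q\|_2^2$, $I=\int|r|^2Q^2$ and $Q_\mu=\sqrt\mu\,Q(\sqrt\mu\,r)$. For all $F\in H^1$,
\begin{equation}\label{GN}
E_0(F)\ge\nu\,[M_c-M(F)],\qquad \nu=\|\nabla F\|_2^2/M_c .
\end{equation}
If $F\ge0$, $M(F)=M_c$ and $E_0(F)\le0$, then $F$ is a translate of $Q_\nu$ \cite{W83,Kwong}.

3) The operator $-\Delta+1-3Q^2$ has one negative eigenvalue, and its kernel is spanned by $\nabla Q$. It is coercive in $H^1$ on functions orthogonal to $Q$, $xQ$, $yQ$ and $|r|^2Q$. The operator $-\Delta+1-Q^2$ is coercive on functions orthogonal to $Q$ \cite{W85,Kwong}.

\section{Solitons and their collapse}

\subsection{2D soliton}

A soliton at rest is $e^{i\mu t}U_\mu$, where $(H+\mu)U_\mu=U_\mu^3$. Let $\Omega$ be small and $\mu$ close to $1$. On functions even in $x$ and $y$ the operator $H+\mu-3Q_\mu^2$ has an inverse bounded uniformly in $\Omega$, since otherwise a weak limit would contradict fact 3. The contraction principle, applied with the nonlinearity $\max(U,0)^3$, gives a locally unique positive solution $U_\mu=Q_\mu+O(\Omega^2)$, smooth in $\mu$. Comparison with the Green function of $-\Delta+\mu$ bounds $U_\mu$, $\Omega^{-2}(U_\mu-Q_\mu)$ and their derivatives in $r$ and $\mu$ by
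\begin{equation}\label{decay}
C(1+|r|)^Ce^{-\sqrt\mu|r|}.
\end{equation}

Put $L_+=H+\mu-3U_\mu^2$, $L_-=H+\mu-U_\mu^2$ and $\Lambda=1+r\cdot\nabla$. Direct calculation gives
\begin{equation}\label{ident}
L_-(|r|^2U_\mu)=-4\Lambda U_\mu,\qquad L_+\partial_\mu U_\mu=-U_\mu,\qquad L_+\Lambda U_\mu=-2\mu U_\mu-4\Omega^2x^2U_\mu .
\end{equation}
Let $m(\mu)=M(U_\mu)$. We pair the last identity with $\partial_\mu U_\mu$ and use $\langle\Lambda U_\mu,U_\mu\rangle=0$. This gives $\mu m'=-4\Omega^2\langle x^2U_\mu,\partial_\mu U_\mu\rangle$, so $m'(1)=(I+o(1))\Omega^2>0$ as $\Omega\to0$. This is the usual stability condition. By scaling, $m$ depends only on $\Omega/\mu$, and integration yields $m(1)=M_c-(\frac12I+o(1))\Omega^2$.

We fix $\ell$ by taking $\mu=1$ for the incoming solitons and write $U=U_1$. For a pair of them
\begin{equation}\label{eta}
\eta=2m(1)/M_c,\qquad 2-\eta=(I/M_c+o(1))\,\Omega^2 .
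\end{equation}
Thus small $\Omega$ corresponds exactly to $\eta$ slightly below $2$.

\subsection{Small norm in a half plane}

Localized virial identities \cite{OT} produce an error $\int|u|^4$ in the cutoff region. Liu \cite{Liu} recently bounded its time integral, using smallness of the norm and a weighted bound on the gradient in that region. We need a version without the gradient. Its proof uses the separation of outgoing and incoming waves, an idea of Enss \cite{Enss}.

\smallskip
{\bf Lemma 1.} {\it There is $\epsilon_0>0$ with the following property. Let $\mathcal I$ be a compact interval of length at most $1$, and let $w\in C(\mathcal I;H^1)$ solve $iw_t+\Delta w+f(w)=F$. If $\sup_{\mathcal I}\|w\|_{L^2(y>0)}+\int_{\mathcal I}\|F\|_2\,dt\le\epsilon_0$, then $\int_{\mathcal I}\int_{y>2}|w|^4\le1$.}

\smallskip
{\it Proof.} Let $X(\mathcal I',a)$ be the $L^4$ norm of $w$ on $\mathcal I'\times\{y>a\}$. We first show that
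\begin{equation}\label{step}
X(\mathcal I',a+l)\le C_0[\epsilon_0+X(\mathcal I',a)^3]\qquad\text{if }a\ge0,\ \mathcal I'\subset\mathcal I,\ |\mathcal I'|\le l^2 .
\end{equation}
By translation and scaling we may take $a=0$, $l=1$. Subtract from $w$ the Duhamel integral of $(F-f(w))1_{y>0}$. By the Strichartz estimates its norm in $L^\infty_tL^2\cap L^4$ is bounded by the right side of (\ref{step}). The remainder $\tilde w$ solves the free equation in $y>0$. Take a smooth $\zeta(y)$ equal to $0$ for $y<1/4$ and to $1$ for $y>1/2$. Then
\[
(i\partial_t+\Delta)(\zeta\tilde w)=\partial_y(2\zeta'\tilde w)-\zeta''\tilde w .
\]

For the part of $\zeta\tilde w$ with negative wavenumbers in $y$ we use the Duhamel formula from the left end of $\mathcal I'$. Its free term obeys the Strichartz estimate. The $y$ factor of its propagator has the kernel
\[
K(s,z)=\frac1{2\pi}\int_{-\infty}^0e^{i\xi z-is\xi^2}d\xi .
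\]
Rotating the contour to the ray $\xi=-e^{-i\pi/4}|\xi|$ gives $|K|+|\partial_zK|\le C/z$ for $s\ge0$, $z\ge1/2$. For $y>1$ the source term is therefore at most
\[
\frac Cy\int_{\mathcal I'}\int_{1/4}^{1/2}\big|e^{i(t-t')\partial_x^2}\tilde w(t',\cdot,y')\big|\,dy'dt' .
\]
By the 1D Strichartz estimate its $L^4$ norm is at most $C\sup_t\|\tilde w\|_{L^2(y>0)}$. For positive wavenumbers we start from the right end of $\mathcal I'$ and get the conjugate kernel. This proves (\ref{step}).

Choose $\rho\le1$ with $(\rho/2C_0)^{1/3}\ge\sqrt2\rho$, and set $\epsilon_0=\rho/2C_0$. Suppose that $|\mathcal I_n|\le4^{-n}$ and $X(\mathcal I_n,2^{1-n})\ge\rho$. Then (\ref{step}) gives $X(\mathcal I_n,2^{-n})\ge\sqrt2\rho$, so one quarter $\mathcal I_{n+1}$ of $\mathcal I_n$ has $X(\mathcal I_{n+1},2^{-n})\ge\rho$. If $X(\mathcal I,2)\ge\rho$, we obtain arbitrarily short intervals on which the $L^4$ norm of $w$ is at least $\rho$. This is impossible. \hfill$\square$

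\subsection{Collapse of the 2D wavefunction}\label{coll}

We now derive a collapse criterion for two peaks at $a_1=(0,y_1)$ and $a_2=a_1+de_y$, with $d$ large. Let $\mathcal B_1$ and $\mathcal B_2$ be the discs about these points with radii $0.405d$ and $0.58d$, and let $\mathcal Z$ be the rest of the plane. In the variable $s=(r-a_1)/d$ put
\[
q=0.95|s-e_y|^2-0.16,\qquad p=q-|s|^2=18.84-0.05|s+19e_y|^2 .
\]
One has $p>0.012$ on $\mathcal B_1$ and $p<-0.016$ on $\mathcal B_2$. Let $\tilde q$ be a smooth nondecreasing function of $|s-e_y|$ that equals $q$ for $|s-e_y|\le50$, is constant far away, and has Hessian at most $1.9$.

Let $g(p)$ vanish for $p\le-0.01$ and equal $p$ for $p\ge0.01$, with $g''$ proportional to $\exp[-(10^{-4}-p^2)^{-2}]$ in between. Put $\chi^2=1-g'(p)$. At a distance $z\le0.01$ below $p=0.01$ we have $\chi^2\ge cz^3g''$ and $g''\le Ce^{-2/z^2}$. Separating the cases $z\gtrless d^{-1/2}$, we get $g''\le Cd^{3/2}\chi^2+Ce^{-2d}$.

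Our virial weight is $\Phi=d^2[\tilde q-g(p)]$. It equals $|r-a_1|^2$ on $\mathcal B_1$ and $0.95|r-a_2|^2-0.16d^2$ on $\mathcal B_2$. On $\mathcal Z$ it satisfies
\begin{equation}\label{weight}
\Phi\ge0.14d^2,\quad 2-\nabla^2\Phi\ge0.1\chi^2,\quad |4-\Delta\Phi|\le Cd^{3/2}\chi^2+Ce^{-2d}1_{|p|<0.01},\quad|\Delta^2\Phi|\le Cd^{-2}.
\end{equation}
We define
\[
J=\int\Phi|u|^2+0.16d^2M_c,\qquad \dot J=2\,{\rm Im}\int\bar u\,\nabla\Phi\cdot\nabla u,\qquad \delta=\int_{\mathcal B_1}|u|^2-M_c,\qquad\tau=e^{-0.8d}.
\]

{\bf Lemma 2.} {\it Let $d$ be large enough. Suppose that $M<2M_c$, $E+\Omega^2d^2<\tau$, and that at $t=0$}
\begin{equation}\label{hyp}
\delta>0,\qquad\int_{|r-a_1|<\sqrt d}\big|\nabla|u|\big|^2>0.99M_c,\qquad J<1.96I,\qquad\dot J<-e^{-0.39d}.
\end{equation}
{\it Then $T^*\le4Ie^{0.39d}$.}

\smallskip
{\it Proof.} We split each peak with a weight of Agmon type \cite{Agmon}. Let $\alpha_1=0.99$ and $\alpha_2=0.69$. Let $\vartheta_j$ be a function of $|r-a_j|$ that vanishes up to radius $\sqrt d$, then solves $\vartheta_j'=\alpha_j(\sin^2\vartheta_j+\tau)^{1/2}$ until it reaches $\pi/2$, and then stays constant. The value $\pi/2$ is reached at radius $0.4d/\alpha_j+O(\sqrt d)$, which is inside $\mathcal B_j$. Put
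\[
F_j=|u|\cos\vartheta_j,\quad G_j=|u|\sin\vartheta_j,\quad \nu_j=\frac{\|\nabla F_j\|_2^2}{M_c},\quad n_j=\int_{\mathcal B_j}G_j^2,\quad n_0=\int_{\mathcal Z}|u|^2 .
\]
Assume that the solution exists up to $t=4Ie^{0.39d}$. We show that until then
\begin{equation}\label{boot}
\delta\ge0,\qquad\nu_1\ge0.99,\qquad\dot J\le-\tfrac12e^{-0.39d}.
\end{equation}
These inequalities are strict at $t=0$, so it suffices to show that they remain strict for as long as they hold.

The norm deficit $\delta_2=M_c-\int_{\mathcal B_2}|u|^2$ is at least $\delta+n_0$. Hence
\begin{equation}\label{Jlow}
1.96I>J\ge\int_{\mathcal B_1}|r-a_1|^2|u|^2+0.95\int_{\mathcal B_2}|r-a_2|^2|u|^2+0.14d^2n_0+0.16d^2\delta_2\ge0 .
\end{equation}
In particular $n_0+\delta\le C/d^2$, $M(F_j)=M_c+O(1/d)$, and the norm outside the two discs of radius $\sqrt d$ is $O(1/d)$.

On $\mathcal B_j$ and on $\mathcal Z$ we have the Sobolev inequality $\|F\|_2\le C(\|\nabla F\|_1+d^{-1}\|F\|_1)$. Applied to $|u|^2$ and $\chi|u|^2$ on $\mathcal Z$, it gives
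\begin{equation}\label{sob}
\int_{\mathcal Z}e(|u|)\ge-\frac{Cn_0^2}{d^2},\qquad
\int_{\mathcal Z}\chi^2|u|^4\le Cn_0\Big(\int_{\mathcal Z}\chi^2|\nabla u|^2+\frac{n_0}{d^2}\Big).
\end{equation}
Applied to $|u|G_j$ on $\mathcal B_j$, it bounds $\int|u|^2G_j^2$ by $Cd^{-1}(\int|\nabla G_j|^2+n_j+\tau)$. Since $|\nabla|u||^2=|\nabla F_j|^2+|\nabla G_j|^2-|\nabla\vartheta_j|^2|u|^2$ and $|u|^4-F_j^4\le2|u|^2G_j^2$, it follows that
\begin{equation}\label{ims}
\int_{\mathcal B_j}e(|u|)\ge E_0(F_j)-(\alpha_j^2+C/d)\,n_j-C\tau .
\end{equation}

Next we note a consequence of fact 2. Suppose that along a sequence $d\to\infty$ we have $\nu_j\le\bar\nu$ and $E_0(F_j)\le o(1)$. By (\ref{Jlow}) a subsequence of $F_j(\cdot+a_j)$ converges in $L^2\cap L^4$. The limit is a translate of $Q_\nu$ with $\nu\le\bar\nu$, so
\begin{equation}\label{width}
\liminf\int|r-a_j|^2F_j^2\ge I/\bar\nu .
\end{equation}
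It follows that for large $d$ the inequality (\ref{GN}) holds for $F_2$ with $\tilde\nu_2=\max(\nu_2,0.48)$ in place of $\nu_2$. Otherwise (\ref{width}) would apply with $\bar\nu=0.48$, and $0.95/0.48>1.96$ contradicts (\ref{Jlow}). As $\alpha_1^2<0.99$ and $\alpha_2^2<0.48$, Eq.~(\ref{ims}) now gives
\begin{equation}\label{two}
\int_{\mathcal B_1}e(|u|)\ge-\nu_1\delta-C\tau,\qquad\int_{\mathcal B_2}e(|u|)\ge\tilde\nu_2(\delta+n_0)-C\tau .
\end{equation}

The energy of the phase is bounded below by the Schwarz inequality (compare \cite{Banica}):
\[
\dot J^2\le4\,[E_0(u)-E_0(|u|)]\int|\nabla\Phi|^2|u|^2 .
\]
The last integral is bounded by (\ref{Jlow}), so $E_0(|u|)\le\tau-ce^{-0.78d}$. Together with (\ref{sob}) and (\ref{two}) this yields
\[
(\nu_1-\tilde\nu_2)\,\delta\ge ce^{-0.78d}-C\tau>0 .
\]
Hence $\delta>0$ and $\nu_2<\nu_1$. Suppose that $\nu_1=0.99$ along a sequence $d\to\infty$. Then $E_0(F_j)\ge-o(1)$ by (\ref{GN}), while $E_0(F_1)+E_0(F_2)\le o(1)$ by (\ref{sob}) and (\ref{ims}). So (\ref{width}) applies to both peaks, and $1.95/0.99>1.96$ contradicts (\ref{Jlow}). The first two inequalities in (\ref{boot}) are therefore strict.

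For the third we use the virial identity
\[
\ddot J=8E_0(u)-4\int\nabla\bar u\cdot(2-\nabla^2\Phi)\nabla u+\int(4-\Delta\Phi)|u|^4-\int(\Delta^2\Phi+4\Omega^2x\Phi_x)|u|^2 .
\]
The trap term is $O(\Omega^2d^2)$. The other integrals receive nothing from $\mathcal B_1$. From $\mathcal B_2$ they receive $-0.4\int_{\mathcal B_2}e(u)\le-cn_0+C\tau$, by (\ref{two}). On $\mathcal Z$ we use (\ref{weight}), (\ref{sob}) and $d^{3/2}n_0\to0$. The result is
\begin{equation}\label{vir}
\ddot J\le C\tau-c\int_{\mathcal Z}\chi^2|\nabla u|^2+Ce^{-2d}\int_{|p|<0.01}|u|^4 .
\end{equation}

Let $\zeta(p)$ be smooth, equal to $1$ for $p\ge-0.011$ and to $0$ for $p\le-0.015$. The function $w=\zeta u$ solves the equation of Lemma 1 with
\[
F=2\nabla\zeta\cdot\nabla u+u\Delta\zeta+\Omega^2x^2\zeta u+(\zeta^3-\zeta)f(u).
\]
The annulus $\mathcal A=\{-0.016<p<-0.01\}$ lies in $\mathcal Z$, and $\chi=1$ there. The inequality $\|u\|_6^3\le C\|u\|_2\|u\|_{H^1}^2$ on $\mathcal A$ gives $\|F\|_2\le C(1+\int_{\mathcal A}|\nabla u|^2)$. By (\ref{Jlow}), $w$ has norm $O(d^{-2})$ in each of the four half planes $\pm x>d/4$ and $\pm(y-y_1)>d/4$. They cover the layer $|p|<0.01$ even after being shifted outwards by $2$. We divide $[0,t]$ into intervals on which Lemma 1 applies and obtain
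\[
\int_0^t\int_{|p|<0.01}|u|^4\le C\Big(1+t+\int_0^t\int_{\mathcal A}|\nabla u|^2\Big).
\]

Integration of (\ref{vir}) now gives $\dot J(t)\le-e^{-0.39d}+C\tau(1+t)$. For $t\le4Ie^{0.39d}$ the last term is $O(e^{-0.41d})$, so (\ref{boot}) persists. But then $J<0$ at $t=4Ie^{0.39d}$, which contradicts (\ref{Jlow}). \hfill$\square$

\section{Soliton collisions}

\subsection{Incoming solitons}

Let $k_1=-k_2=k>0$ and $\theta_1=-\theta_2=\theta/2$. The incoming pair is $R=R_1+R_2$, where
\[
R_j=U(x,y-2k_jt)\exp[ik_j(y-2k_jt)+i(1+k^2)t+i\theta_j]
\]
are exact solutions of Eq.~(\ref{nls}). Their centers cross at $t=0$, and their relative phase is $\theta$. The solution that describes the collision is built from $t=-\infty$, as in Refs.~\cite{Merle,MM}.

\smallskip
{\bf Lemma 3.} {\it For small $\Omega$ and any $k$, $\theta$ there is exactly one solution with $\|u-R\|=O(e^{3kt})$ as $t\to-\infty$. It depends continuously on $\theta$, and it is the limit of the solutions with $u(t')=R(t')$ as $t'\to-\infty$.}

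\smallskip
{\it Proof.} Here the constants may depend on $\Omega$ and $k$. On $\Sigma$ the operator $L_+$ has one negative eigenvalue and the kernel $\partial_yU$, by perturbation from fact 3. Also $L_-\ge0$ has the kernel $U$, and $m'>0$. Under these conditions the flow linearized at one soliton grows at most linearly in time \cite{W85}.

Consider now $iw_t=Hw-2|R|^2w-R^2\bar w$ on $[t,t+T]$. Differentiating the norm and the quadratic energy of $w$, we find, with $C$ independent of $T$,
\[
\|w(t+T)\|^2\le C\|w(t)\|^2+C(1+T)\sup_{t\le t'\le t+T}\sum_j\int e^{-|r-2k_jt'e_y|}|w(t')|^2 .
\]
Let $t\to-\infty$ with $\|w(t)\|=1$. In the rest frame of either soliton a subsequence converges locally in $L^2$, uniformly in time, to a solution of the equation linearized at that soliton alone. Hence $\limsup\|w(t+T)\|^2\le C(1+T)^3$. We fix $T$ so large that the propagator has norm below $\frac12e^{kT}$ for all sufficiently negative $t$.

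For Eq.~(\ref{nls}), the map that advances $u-R$ from $t$ to $t+T$ then has Lipschitz constant at most $e^{kT}$ on a small fixed ball. By (\ref{decay}) it moves the origin by $O(e^{3kt})$. Summing a geometric series, we see that the solutions started at $t'$ satisfy $\|u-R\|\le Ce^{3kt}$. Two solutions that obey this bound from time $t'$ on differ at time $t$ by at most $Ce^{k(t-t')}e^{3kt'}$, uniformly in $\theta$. This gives convergence, uniqueness and continuity. \hfill$\square$

\smallskip
By uniqueness, the reflection $y\to-y$ changes $\theta$ into $-\theta$. The solution is even in $y$ for $\theta=0$ and odd for $\theta=\pi$.

\subsection{Equations for the soliton parameters}

In this subsection and the next, $o(1)$ refers to the limit $k+\Omega/k\to0$ and is uniform in $t$ and $\theta$. For $t<0$ put $d=-4kt$ and
\[
\kappa=c_*d^{-1/2}e^{-d},\qquad h=\kappa^{1/4},\qquad\bar\kappa=h^3(h+k).
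\]
By the asymptotics of $Q$, the constant $c_*$ can be chosen so that both $\int Q^3(r)Q(r-de_y)$ and $\int Q^3(r)Q_y(r-de_y)$ equal $(1+o(1))I\kappa/32$. We consider only times with $h\le2k^{3/5}$. Then $d$ is large and $kh\le\dot h=(1+o(1))kh$.

Following \cite{W85,MR}, we write
\[
u=W_1+W_2+\varepsilon,\qquad W_j=U_{\mu_j}(x,y-y_j)\,e^{i\gamma_j+ik_j(y-y_j)} .
\]
Let $\varphi_j+i\psi_j$ be $\varepsilon$ with the phase of $W_j$ removed and the origin moved to $(0,y_j)$. By the implicit function theorem the six parameters are fixed by
\[
\langle\varphi_j,|r|^2U_{\mu_j}\rangle=\langle\varphi_j,yU_{\mu_j}\rangle=\langle\psi_j,U_{\mu_j}\rangle=0 .
\]
Put $\mu_*=\max_j|\mu_j-1|$. We assume, and later verify, that
\begin{equation}\label{tube}
\mu_*+|y_1-2kt|+|y_2+2kt|+\|\varepsilon\|\le h^{1/40}.
\end{equation}
By (\ref{decay}), any overlap integral of $W_1$ with $W_2$ is then $O(d^C\kappa)$. Replacing $W_j$ in it by $e^{i\gamma_j}Q(r-2k_jte_y)$ causes an error $O(d^C(k+h^{1/40})\kappa)=o(\bar\kappa)$.

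Let $\rho_j=\dot\gamma_j-k_j\dot y_j-\mu_j+k^2$. In the frame of soliton $j$, Eq.~(\ref{nls}) reads
\[
\partial_t\varphi_j=L_-\psi_j-\dot\mu_j\partial_\mu U_{\mu_j}+(\dot y_j-2k_j)\partial_yU_{\mu_j}+\dots,\qquad
\partial_t\psi_j=-L_+\varphi_j-\rho_jU_{\mu_j}+\dots
\]
Denote by $T$ the largest of the rates $|\dot\mu_j|$, $|\dot y_j-2k_j|$, $|\rho_j|$. When tested on functions bounded by (\ref{decay}), the omitted terms are $O(\|\varepsilon\|^2+T\|\varepsilon\|+(1+T)d^C\kappa)$. Differentiating the orthogonality conditions and using (\ref{ident}), we obtain
\begin{equation}\label{rates}
T\le C(\|\varepsilon\|+d^C\kappa),\qquad\dot\mu_j=b_j+O(\|\varepsilon\|^2+d^C\kappa),
\end{equation}
where the chirp $b_j$ is defined by
\[
b_j=-\frac{4\langle\psi_j,\Lambda U_{\mu_j}\rangle}{\langle\partial_\mu U_{\mu_j},|r|^2U_{\mu_j}\rangle}=\Big(\frac8I+o(1)\Big)\langle\psi_j,\Lambda U_{\mu_j}\rangle .
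\]
The last identity in (\ref{ident}) then gives
\begin{equation}\label{bdot}
\dot b_j=(16/I+o(1))\langle W_j,\varepsilon\rangle+O(\|\varepsilon\|^2+d^C\kappa+\Omega^2\|\varepsilon\|).
\end{equation}

The exchange of norm and momentum requires better accuracy. We obtain it by adding localized quadratic terms, as in Refs.~\cite{MMT,JL}. Take smooth functions $\sqrt{\chi_j}$ of $y/d$, mirror images of each other, with $\chi_1+\chi_2=1$ and $\chi_1=1$ for $y<-d/4$. For $\mathcal O=1$ or $\mathcal O=-i\partial_y$ define
\[
\mathcal K_j=\langle\mathcal OW_j,W_j+2\varepsilon\rangle+\tfrac12\langle(\chi_j\mathcal O+\mathcal O\chi_j)\varepsilon,\varepsilon\rangle .
\]
If $W_2$ were absent and $\chi_1=1$, then $\mathcal K_1$ would be the conserved norm or momentum of $W_1+\varepsilon$. All terms that would be present in that case therefore cancel in $\dot{\mathcal K}_1$. The remaining terms are of four kinds.

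1) The term $2\langle\mathcal OW_1,iY\rangle$, where $Y=f(W_1+W_2)-f(W_1)-f(W_2)$.

2) Other terms that contain both solitons. They carry a factor $\varepsilon$ or $T$ and are $o(\bar\kappa)$.

3) Terms with $W_2$ on the support of $\chi_1$, or with $W_1$ on the support of $\chi_2$. They are $O(e^{-cd}(\|\varepsilon\|^2+T^2))$.

4) Terms without solitons. After integration by parts they contain a derivative of $\chi_1$ and are $O(\|\varepsilon\|^2/d)$.

The same holds for $\mathcal K_2$. The first term is evaluated from $Y\simeq2|W_1|^2W_2+W_1^2\bar W_2$. Let $N_j=\mathcal K_j-m(1)$ for $\mathcal O=1$, let $P_j=\mathcal K_j$ for $\mathcal O=-i\partial_y$, and put $\Theta=\gamma_1-\gamma_2$. Up to errors $o(\bar\kappa+\|\varepsilon\|^2)$,
\begin{equation}\label{flux}
\dot N_1=-\dot N_2=\tfrac I{16}\kappa\sin\Theta,\qquad\dot P_1=-\dot P_2=\tfrac I{16}\kappa\cos\Theta .
\end{equation}

Conservation of the norm gives $N_1+N_2=O(d^C\kappa)$. Also $N_j=2\langle W_j,\varepsilon\rangle+O(\|\varepsilon\|^2+\Omega^2\mu_*)$. We introduce the detuning, the chirp difference and the norm difference,
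\[
D=\mu_1-\mu_2,\qquad B=b_1-b_2,\qquad S=8(N_1-N_2)/I .
\]
Equations (\ref{rates})--(\ref{flux}) become
\begin{equation}\label{sys}
\begin{aligned}
\dot\Theta&=D+O(\|\varepsilon\|+d^C\kappa),\\
\dot D&=B+O(\|\varepsilon\|^2+d^C\kappa),\\
\dot b_{1,2}&=\pm(\tfrac12+o(1))S+O\big(\|\varepsilon\|^2+d^C\kappa+\Omega^2(\|\varepsilon\|+\mu_*)\big),\\
\dot S&=\kappa\sin\Theta+o(\bar\kappa+\|\varepsilon\|^2).
\end{aligned}
\end{equation}
To leading order this is the pendulum equation $d^4\Theta/dt^4=\kappa\sin\Theta$.

It remains to control $\varepsilon$. Let $\mathcal F=E+(1+k^2)M-2k(P_1-P_2)$ and
\[
\mathcal G=\frac{16}I[\mathcal F(t)-\mathcal F(-\infty)]+\kappa .
\]
By (\ref{flux}),
\begin{equation}\label{Gdot}
\dot{\mathcal G}=\dot\kappa\,(1-\cos\Theta)+o(k)(\bar\kappa+\|\varepsilon\|^2),\qquad\mathcal G(-\infty)=0 .
\end{equation}
We expand $\mathcal F$ in $\varepsilon$, using $(H+2ik_j\partial_y+k^2+\mu_j)W_j=f(W_j)$. Up to errors $o(\bar\kappa+\|\varepsilon\|^2)+O(\Omega^2\mu_*^2)$ there are four contributions.

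1) The separate solitons give $\sum_j[E(U_{\mu_j})+m(\mu_j)]$. This equals $\mathcal F(-\infty)$ within the error, because $E(U_\mu)+m(\mu)$ has the derivative $(1-\mu)m'$.

2) Their overlap gives $-2\langle f(W_2),W_1\rangle=-\frac I{16}\kappa\cos\Theta$.

3) The linear term is $2\sum_j(1-\mu_j)\langle W_j,\varepsilon\rangle=-\frac I{16}DS$.

4) The quadratic term is the sum over $j$ of $\langle L_+\varphi_j,\varphi_j\rangle+\langle L_-\psi_j,\psi_j\rangle$, with $\varepsilon$ replaced by $\sqrt{\chi_j}\,\varepsilon$.

By fact 3 the quadratic term is at least $c\|\varepsilon\|^2-C\sum_j\langle W_j,\varepsilon\rangle^2$. The Schwarz inequality for the form $L_-$ gives in addition
\[
\langle L_-\psi,\psi\rangle\ge\frac{\langle L_-\psi,|r|^2U_\mu\rangle^2}{\langle L_-|r|^2U_\mu,|r|^2U_\mu\rangle}=\Big(\frac4I+o(1)\Big)\langle\psi,\Lambda U_\mu\rangle^2 .
\]
So the quadratic term is also at least $\frac I{16}(b_1^2+b_2^2)-C\sum_j\langle W_j,\varepsilon\rangle^2-o(\|\varepsilon\|^2)$. We combine the two bounds with the weights $0.02$ and $0.98$, use $b_1^2+b_2^2\ge B^2/2$, and arrive at
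\begin{equation}\label{en}
0.49B^2+c\|\varepsilon\|^2+\kappa(1-\cos\Theta)\le DS+\mathcal G+CS^2+C\Omega^2\mu_*^2+o(\bar\kappa).
\end{equation}

\subsection{Slow collisions}\label{slow}

We fix first a large number $K$, then a small number $\sigma$, and then take $k+\Omega/k$ small. The motion has four stages. In each of them we assume (\ref{tube}) and some further bounds, and recover them with better constants. By continuity they then hold throughout the stage. It is convenient to use
\[
(\xi_0,\xi_1,\xi_2,\xi_3)=(\Theta,\ D/h,\ B/h^2,\ S/h^3)
\]
and the normal modes
\[
z_\pm=\tfrac14(\xi_0\pm\xi_1+\xi_2\pm\xi_3),\qquad z_1=\tfrac12(\xi_0-\xi_2),\qquad z_2=\tfrac12(\xi_1-\xi_3).
\]

{\it Approach.} This stage ends at the time $t_0$ when $h=Kk$. Assume $\|\varepsilon\|^2\le C_1\bar\kappa$, which holds near $t=-\infty$ by Lemma 3. By (\ref{rates}), the left side of (\ref{tube}) is $O(\sqrt{\bar\kappa}/k)=O(h)$. We integrate (\ref{sys}) from the last line upwards, and also (\ref{Gdot}). This gives
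\[
|S|\le C_Kh^3,\qquad|B|\le C_K\sqrt{\bar\kappa},\qquad|D|\le C_K\sqrt{\bar\kappa}/k,\qquad\mathcal G\le3\bar\kappa,
\]
where $C_K$ does not depend on $C_1$. The right side of (\ref{en}) is thus at most $C_K\bar\kappa$, and the assumption is recovered if $C_1$ is large.

In the time $s=k(t-t_0)$, the errors in the equations for $(\Theta,D/k,B/k^2,S/k^3)$ are $o(1)e^{3s/2}$. By the Gronwall inequality these functions converge uniformly on $s\le0$ to the solution of
\[
\Theta''''=K^4e^{4s}\sin\Theta,\qquad(\Theta,\Theta',\Theta'',\Theta''')\to(\theta,0,0,0)\quad(s\to-\infty),
\]
and its derivatives. For $0\le\theta\le5\sigma$ the limit solution stays between $\theta$ and $C_K\theta<\pi$, so its three derivatives are nonnegative. Therefore $z_+(t_0)>\sigma$ when $\theta=5\sigma$. Moreover, whenever $|z_+(t_0)|\le\sigma$, we have up to $o(1)$
\begin{equation}\label{init}
|z_-(t_0)|\le\sigma,\qquad|z_1(t_0)|+|z_2(t_0)|\le2\sigma,\qquad\sup_{t\le t_0}|\Theta|\le4\sigma .
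\end{equation}

{\it Choice of the phase.} Let $t_1$ be the time when $h=k^{3/5}$. We follow the solution on $[t_0,t_1]$ for as long as $|z_+|\le\sigma$, assuming $|\xi_n|\le20\sigma$ and $\|\varepsilon\|^2\le\kappa$. By (\ref{rates}), the left side of (\ref{tube}) is $O(h^2/k)=O(h^{1/3})$. In particular $\Omega^2\mu_*=o(h^3)$ and $\Omega^2\mu_*^2=o(\kappa)$. With the index taken modulo $4$, the system (\ref{sys}) becomes
\begin{equation}\label{cyc}
\dot\xi_n=h\big[\xi_{n+1}+O(|\xi|^3+|\xi|k/h)+o(1)\big].
\end{equation}
By the choice of $K$ and $\sigma$ we get $|\dot z_\pm\mp hz_\pm|\le h\sigma/10$. Hence $|z_-|\le2\sigma$, and $|z_+|$ is strictly increasing whenever it equals $\sigma$.

The oscillating modes are controlled by the energy. Let $Z$ be the largest value of $(z_1^2+z_2^2)^{1/2}$ reached so far. By (\ref{init}), $|\Theta|\le4\sigma+Z+o(1)$ at all earlier times. Equation (\ref{Gdot}) then gives $\mathcal G/\kappa\le\frac12(4\sigma+Z)^2+o(1)$. We divide (\ref{en}) by $\kappa$ and use the identity
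\[
\tfrac12\xi_0^2+\tfrac12\xi_2^2-\xi_1\xi_3=4z_+z_-+z_1^2+z_2^2 .
\]
This yields $Z^2\le9\sigma^2+0.51(4\sigma+Z)^2$, so $Z\le12\sigma$. Thus $|\xi_n|\le15\sigma$ and $\mathcal G\le120\sigma^2\kappa$, and (\ref{en}) gives $\|\varepsilon\|^2\le C\sigma^2\kappa$. The assumptions are recovered.

For $\theta=0$ we have $z_+\equiv0$ by symmetry. Let $\theta_*\in(0,5\sigma]$ be the infimum of the positive phases for which $|z_+|$ reaches $\sigma$ on $[t_0,t_1]$. By continuous dependence the solution with phase $\theta_*$ exists up to $t_1$, and the maximum of $|z_+|$ equals $\sigma$. This value cannot be taken before $t_1$, because $|z_+|$ would then exceed it. Replacing $\theta_*$ by $-\theta_*$ if necessary, we have $z_+(t_1)=\sigma$. From now on we consider this solution.

{\it Linear growth.} Put $t_2=t_1+k^{-3/5}\ln10^4$. On $[t_1,t_2]$ we have $h=(1+o(1))k^{3/5}$. Assume $|\xi_n|\le2\cdot10^4\sigma$ and $\|\varepsilon\|^2\le\kappa$. Then (\ref{cyc}) holds with $k/h=o(1)$, and $\mathcal G$ changes by $o(\kappa)$. For small $\sigma$ the mode $z_+$ grows by the factor $10^4$ up to a small relative error, while the other modes stay below $15\sigma$. Equation (\ref{en}) again gives $\|\varepsilon\|^2\le C\sigma^2\kappa$. At $t_2$ all four $\xi_n$ are therefore within one percent of $10^4\sigma$, and $\mathcal G\le10^{-5}B^2$. We denote the values at $t_2$ by $D_2$, $B_2$, $S_2$.

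{\it Runaway.} Now $h$ stands for $k^{3/5}$, and constants may depend on $\sigma$. We follow the solution until $D=h^{1/20}$. We assume $t-t_2\le h^{-1.6}$, so that $\kappa=(1+o(1))h^4$. We also assume $D\ge D_2/2$ and
\begin{equation}\label{run}
B\ge\tfrac12B_2(D/D_2)^{0.47},\qquad0.4B^2\le DS,\qquad\|\varepsilon\|^2\le C_2DS,\qquad S\le C_3DB .
\end{equation}
The first two bounds give $S\ge ch^{3.06}$ and $B/D\ge ch^{1.53}\gg k$. Consequently $\Omega^2+d^C\kappa+\|\varepsilon\|^2=o(S)$ and $d^C\kappa+\|\varepsilon\|^2=o(B)$. The system (\ref{sys}) reduces to
\begin{equation}\label{red}
\dot D=(1+o(1))B,\qquad\dot b_{1,2}=\pm(\tfrac12+o(1))S,\qquad\dot B=(1+o(1))S .
\end{equation}
So $D$ and $B$ increase. For integrals starting at $t_2$ we get
\[
\int\|\varepsilon\|^2dt\le CDB,\qquad\int\|\varepsilon\|\,dt\le C\Big(\int\frac SB\,dt\Big)^{1/2}\Big(\int DB\,dt\Big)^{1/2}\le CD|\ln h|^{1/2}.
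\]
Moreover $\|\varepsilon\|^2\le CD^2B\le CD^2\|\varepsilon\|$. The left side of (\ref{tube}) is thus at most $C(h^{1/3}+D|\ln h|^{1/2})$. This recovers (\ref{tube}) and shows that $\Omega^2\mu_*^2=o(B^2)$.

By (\ref{Gdot}), $\mathcal G$ changes by $o(\kappa+kDB)=o(B^2)$. Since $S^2\le C_3B\,DS=o(DS)$, Eq.~(\ref{en}) gives
\[
0.48B^2+c\|\varepsilon\|^2\le DS .
\]
This recovers the second and third bounds in (\ref{run}). With (\ref{red}) it shows that the derivative of $\ln B$ with respect to $\ln D$ is at least $0.47$, which recovers the first. The last line of (\ref{sys}) gives $S\le S_2+C\kappa D/B_2+o(DB)\le CDB$, with $C$ independent of $C_3$. Finally, $t-t_2\le Ch^{-1.53}$, by integration of $1/B$ with respect to $D$.

The value $D=h^{1/20}$ is therefore reached at some time $t_3$. Since $|b_j(t_2)|\le Ch^2$, at that time
\begin{equation}\label{end}
B\ge ch^{1.5535},\qquad S\ge ch^{3.06},\qquad b_{1,2}=\pm(\tfrac12+o(1))B,\qquad\|\varepsilon\|^2\le Ch^{1/20}S,\qquad\|\varepsilon\|^2\le Ch^{1/10}B .
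\end{equation}

We now apply Lemma 2 at $t_3$, with $a_j=(0,y_j)$ and $d=y_2-y_1$, so that $e^{-d}=h^{4+o(1)}$. The norm is $2m(1)<2M_c$. The energy is $O(k^2+\Omega^2)=O(h^{10/3})$, while $\tau=h^{3.2+o(1)}$. By (\ref{tube}), $J=1.95I+o(1)$. The second condition in (\ref{hyp}) holds because $|u|\to Q$ in $L^2$ near $a_1$ and the gradient norm is lower semicontinuous. Next, (\ref{decay}) and (\ref{end}) give
\[
\delta=m(1)-M_c+N_1+O(\|\varepsilon\|^2+d^Ce^{-0.81d})=(I/16+o(1))S>0 .
\]
Integration by parts in the terms linear in $\varepsilon$ gives
\[
\dot J=-8\langle\psi_1,\Lambda U_{\mu_1}\rangle-7.6\langle\psi_2,\Lambda U_{\mu_2}\rangle+O(k+d^Ce^{-0.405d}+d\|\varepsilon\|^2)=-(I/40+o(1))B .
\]
This is below $-e^{-0.39d}=-h^{1.56+o(1)}$, so all the conditions hold.

The solution collapses within a time $h^{-1.56+o(1)}\ll1/k$ after $t_3$. Hence $T^*=(1+o(1))t_1<0$, and at this moment the distance between the solitons is
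\begin{equation}\label{dist}
(12/5+o(1))\ln(1/k).
\end{equation}
The conditions of Lemma 2 are strict inequalities. They therefore survive small changes of $\theta$ and small perturbations of the data in $\Sigma$.

\subsection{Fast collisions}

For large $k$ the standard Strichartz argument applies \cite{LLT}, with constants independent of $\Omega$, $k$ and $\theta$. Put $w=u-R$ and $Y=f(R)-f(R_1)-f(R_2)$, so that $\|Y(t)\|_2\le Ce^{-3k|t|}$. On a short interval $\mathcal I$ starting at $t'$, the norm $X$ of $w$ in $L^\infty_tL^2\cap L^4$ satisfies
\[
X\le C\Big(\|w(t')\|_2+\int_{\mathcal I}\|Y\|_2\,dt\Big)+C(|\mathcal I|^{1/2}+X^2)X .
\]
We iterate this over intervals of a fixed small length. As long as $w$ stays small, errors grow at most like $e^{\Gamma t}$, with an absolute constant $\Gamma$. For $k>\Gamma$ the contribution of $t'\to-\infty$ vanishes by Lemma 3. On the interval ending at $t$ we therefore have
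\[
X\le C\int_{-\infty}^te^{\Gamma(t-t'')}\|Y(t'')\|_2\,dt''\le\frac Cke^{\Gamma t}.
\]
Up to $t=(\ln k)/2\Gamma$ this is at most $Ck^{-1/2}$. The $L^4$ norm stays finite, so there is no collapse until then.

For $\theta=\pi$ there is no collapse at any velocity, by the usual symmetry argument. The solution vanishes on $y=0$, and each half has the norm $m(1)<M_c$. Equation (\ref{GN}) then bounds the gradient for all times.

\subsection{Critical velocity}\label{crit}

We have proved the following.

\smallskip
{\bf Theorem.} {\it For every $\theta_0>0$ there are $c_0,C_0>0$ such that, for $0<\Omega\le c_0^2$, the collision defined in Lemma 3 has these properties.}

(a) {\it For every $k$ with $\Omega/c_0\le k\le c_0$ there is a nonempty open set of phases $|\theta|<\theta_0$ for which the solution collapses at a finite time $T^*<0$. The same is true of the sum of two solitons with such a phase, launched from any sufficiently large distance.}

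(b) {\it For $k\ge C_0$ and every $\theta$ the solution exists up to the time $\max(1,c_0\ln k)$, and until then $\|u-R\|_2\le C_0k^{-1/2}$.}

(c) {\it For $\theta=\pi$ the solution never collapses.}

\smallskip
In the original units the velocity of each soliton is $v=k/\ell=k\sqrt{\omega/\Omega}$. By Eq.~(\ref{eta}), the range in (a) is that of Eq.~(\ref{range}). We say that collapse occurs during the collision if $T^*\le1$, that is, no later than one soliton time unit after the centers would have crossed. Let $v_c(\eta)$ be the supremum of the velocities at which this happens for some phase. For $\eta$ close to $2$ the theorem gives
\begin{equation}
c\,\sqrt\omega\,(2-\eta)^{-1/4}\le v_c(\eta)\le C\sqrt\omega\,(2-\eta)^{-1/4}.
\end{equation}
Any other fixed waiting time only changes $C$. The lower end of the range (\ref{range}) tends to zero as $\eta\to2$. So a collision at any given velocity leads to collapse for suitable phases, once the solitons are close enough to the critical norm.

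\section{Conclusions}

We have proved that the head-on collision of two stable solitons in a harmonic quasi 1D potential can produce a singularity in finite time. We have also bounded the critical velocity from both sides, with the exponent predicted by the variational formula (\ref{var}). The collapse found here starts from an instability of the in-phase approach. The solitons exchange atoms through their tails, and one of them becomes supercritical while they are still many widths apart, at the distance (\ref{dist}).

The result has limits. It covers only $\eta$ close to $2$, and the constants $c$ and $C$ are not evaluated. The set of phases that we obtain may be very narrow, and the exactly in-phase collision is not decided. We have also not excluded a collapse long after a fast collision.

\end{document}
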